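# Liouville theory on the pseudosphere: construction, the ZZ formula and the vacuum block

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma\in(0,2)$ we construct Liouville conformal field theory on the hyperbolic plane, by sending the Dirichlet boundary value on the disc to $+\infty$. We prove the predictions made in 2001 by Zamolodchikov and Zamolodchikov for its basic vacuum. The one-point function is given by their formula, the state space is the Virasoro vacuum module, and the two-point function is a single conformal block. We deduce the semiclassical exponentiation of the four-point vacuum block.

## 1. Introduction

### 1.1 The problem and previous results

Liouville theory is expected to have two kinds of conformal boundary condition. In the first (FZZT), the field is free on the boundary. In the second (ZZ), proposed in [ZZ], the field is infinite on the boundary and fluctuates around the complete hyperbolic metric. Assuming the bootstrap axioms, [ZZ] derived its one-point function and predicted that the basic, or $(1,1)$, vacuum carries only descendants of the identity.

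The rigorous theory so far covers closed surfaces and FZZT boundaries.

- On the sphere, the construction, the DOZZ formula and the bootstrap are in [DKRV, KRV, GKRV].
- For FZZT boundaries, the construction is in [HRV], the structure constants are in [ARS, ARSZ], and the bootstrap is in [B26].
- Semiclassical limits in these two settings are in [LRV, Ce].

To my knowledge the ZZ theory had not been constructed, and its link with the path integral had been tested only perturbatively [ZZ, MT]. A different exponential model on the hyperbolic plane is studied in [GT].

Al. Zamolodchikov [Za] conjectured that four-point Virasoro blocks exponentiate at large central charge. There are algebraic derivations in the physics literature [BDK, E26]. An analytic proof for the one-point torus block is in [DGP], which lists the other geometries as open.

### 1.2 Setting

Fix $\gamma\in(0,2)$ and $\mu>0$, and put
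$$Q=\tfrac\gamma2+\tfrac2\gamma,\qquad \Delta_\alpha=\tfrac\alpha2\big(Q-\tfrac\alpha2\big),\qquad c=1+6Q^2 .$$
We work on the unit disc $\mathbb D$ or the upper half-plane $\mathbb H$. Let $G(x,y)=G_x(y)\sim-\log|x-y|$ be the Dirichlet Green function, and write $G\nu=\int G_x\,d\nu(x)$. Let $R$ be the conformal radius, equal to $1-|x|^2$ on $\mathbb D$ and to $2\operatorname{Im}x$ on $\mathbb H$.

Let $X$ be the Gaussian free field with covariance $G$. Its multiplicative chaos is $\mathsf M(dy)={:}e^{\gamma X(y)}{:}\,dy$, and we set $M=R^{\gamma^2/2}\mathsf M$. If $\int e^{\gamma f}dM<\infty$ almost surely, define
$$Z(f)=E\,e^{-\mu\int e^{\gamma f}dM},\qquad dP_f=Z(f)^{-1}e^{-\mu\int e^{\gamma f}dM}\,dP .$$
For $h$ harmonic, $\phi=X+h$ under $P_h$ is the Liouville field with boundary values $h$. On $\mathbb D$ we always take $h$ bounded.

A *configuration* is a formal product $A=\prod_iV_{\alpha_i}(x_i)$, with distinct points $x_i$ and real charges $\alpha_i<Q$. Put $G_A=\sum_i\alpha_iG_{x_i}$.

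Fix a smooth, compactly supported, radial probability density $\varrho$, scaled so that $\iint\log|x-y|\,\varrho(x)\varrho(y)\,dx\,dy=0$. Let $\phi_\varepsilon$ be the mollification of $\phi$ by $\varrho$ at scale $\varepsilon$, and put $A_\varepsilon=\prod_i\varepsilon^{\alpha_i^2/2}e^{\alpha_i\phi_\varepsilon(x_i)}$. By the Cameron–Martin formula,
$$\langle A\rangle_h:=\lim_{\varepsilon\to0}E_hA_\varepsilon=\mathcal N_h(A)\frac{Z(h+G_A)}{Z(h)},\tag{1.1}$$
where
$$\mathcal N_h(A)=\prod_iR(x_i)^{\alpha_i^2/2}e^{\alpha_ih(x_i)}\prod_{i<j}e^{\alpha_i\alpha_jG(x_i,x_j)}.$$
If $\psi$ is conformal and $h=h'\circ\psi+Q\log|\psi'|$, then
$$\Big\langle\prod V_{\alpha_i}(x_i)\Big\rangle_h=\prod|\psi'(x_i)|^{2\Delta_{\alpha_i}}\Big\langle\prod V_{\alpha_i}(\psi(x_i))\Big\rangle_{h'}.\tag{1.2}$$

### 1.3 New results

Take a constant boundary value $h=b$ on $\mathbb D$.

**Theorem 1 (construction).** As $b\to+\infty$, the law of $\phi$ under $P_b$ converges weakly in $H^{-2}_{\rm loc}(\mathbb D)$ to a probability measure $P^{ZZ}$. This measure is invariant under $\phi\mapsto\phi\circ\psi+Q\log|\psi'|$ for every automorphism $\psi$ of $\mathbb D$. For every configuration,
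$$\langle A\rangle:=\lim_{b\to\infty}\langle A\rangle_b=\lim_{\varepsilon\to0}E^{ZZ}A_\varepsilon\in(0,\infty).$$
These correlation functions are continuous and Möbius covariant. For $B=\prod_j V_{\beta_j}(y_j)$ disjoint from $A$,
$$\Big|\log\frac{\langle AB\rangle}{\langle A\rangle\langle B\rangle}\Big|\le\sum_{i,j}|\alpha_i\beta_j|\,G(x_i,y_j).\tag{1.3}$$

**Theorem 2 (the ZZ formula).** For all $\alpha<Q$ we have $\langle V_\alpha(x)\rangle=U(\alpha)R(x)^{-2\Delta_\alpha}$, where
$$U(\alpha)=\Big(\pi\mu\frac{\Gamma(\gamma^2/4)}{\Gamma(1-\gamma^2/4)}\Big)^{-\alpha/\gamma}\frac{\Gamma(\frac\gamma2Q)\,\Gamma(1+\frac2\gamma Q)}{\Gamma(\frac\gamma2(Q-\alpha))\,\Gamma(1+\frac2\gamma(Q-\alpha))}.\tag{1.4}$$

For the next statement, transport the theory to $\mathbb H$ by (1.2). Let $\mathcal E$ be the real vector space spanned by the formal expressions $\int\varphi(x)\prod_iV_{\alpha_i}(x_i)\,dx$, including the empty product. Here $\varphi$ is smooth and compactly supported on tuples of distinct points of $\mathbb H\cap\mathbb D$. Reflection in the unit semicircle is defined by $V_\alpha(x)^\sigma=|x|^{-4\Delta_\alpha}V_\alpha(1/\bar x)$.

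For $n\ge-1$, let $L_n$ act on $\varphi$ as the transpose of
$$\mathcal L_n=\sum_i\big(x_i^{n+1}\partial_{x_i}+\bar x_i^{n+1}\partial_{\bar x_i}+(n+1)\Delta_{\alpha_i}(x_i^n+\bar x_i^n)\big).$$
For a word $\mathbf n=(n_1,\dots,n_k)$ of positive integers, possibly empty, put $|\mathbf n|=\sum n_i$ and $\ell_{\mathbf n}(A)=\langle L_{n_1}\cdots L_{n_k}A\rangle$.

Let $\mathcal P_N$ be the set of words with $2\le n_1\le\dots\le n_k$ and $|\mathbf n|=N$. For $c>1$, the vectors $L_{-n_k}\cdots L_{-n_1}|0\rangle$ with $\mathbf n\in\mathcal P_N$ form a basis of level $N$ of the irreducible Virasoro vacuum module [IK]. Let $K_N$ be their Gram matrix.

**Theorem 3 (solution of the theory).** The form $(B,A)=\langle B^\sigma A\rangle$ on $\mathcal E$ is positive semidefinite. The associated Hilbert space is the completed vacuum module of central charge $c$, and
$$\langle B^\sigma A\rangle=\sum_{N\ge0}\ \sum_{\mathbf n,\mathbf n'\in\mathcal P_N}\ell_{\mathbf n}(B)\,K_N^{-1}(\mathbf n,\mathbf n')\,\ell_{\mathbf n'}(A).\tag{1.5}$$
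In particular, if $x_1,x_2$ are at hyperbolic distance $\log(1/q)$, then
$$\frac{\langle V_{\alpha_1}(x_1)V_{\alpha_2}(x_2)\rangle}{\langle V_{\alpha_1}(x_1)\rangle\langle V_{\alpha_2}(x_2)\rangle}=\mathcal F_c(\Delta_{\alpha_1},\Delta_{\alpha_2};q):=\sum_{N\ge0}q^N\sum_{\mathbf n,\mathbf n'\in\mathcal P_N}p_{\mathbf n}(\Delta_{\alpha_1})K_N^{-1}(\mathbf n,\mathbf n')p_{\mathbf n'}(\Delta_{\alpha_2}),\tag{1.6}$$
where $p_{\mathbf n}(\Delta)=R^{2\Delta}\mathcal L_{n_k}\cdots\mathcal L_{n_1}R^{-2\Delta}|_{x=i}$. The series converges for all $q\in(0,1)$.

The series $\mathcal F_c=1+\frac{32\Delta_1\Delta_2}{c}q^2+\cdots$ is the normalized four-point vacuum block, with weights $\Delta_1$ at $\pm iq$ and $\Delta_2$ at $\pm i$. Its cross-ratio is $4q/(1+q)^2$. Any set of at least two points can be split by a geodesic, so (1.4) and (1.5) determine all correlation functions recursively.

For $x_1,x_2\in\mathbb D$ and $s=(s_1,s_2)\in(-\infty,2)^2$, put $H_s=s_1G_{x_1}+s_2G_{x_2}$. Define $I(s)=\inf_{\zeta\in H^1_0(\mathbb D)}J(\zeta,s)$, where
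$$J(\zeta,s)=\frac1{4\pi}\int|\nabla\zeta|^2+\frac4\pi\int\big(e^{\zeta+H_s}-1-\zeta-H_s\big)R^{-2}.$$

**Theorem 4 (exponentiation of the vacuum block).** With $q$ as in Theorem 3,
$$\lim_{\gamma\to0}\gamma^2\log\mathcal F_c(\Delta_{s_1/\gamma},\Delta_{s_2/\gamma};q)=s_1s_2G(x_1,x_2)-I(s_1,s_2)+I(s_1,0)+I(0,s_2).$$

For the minimizer $\zeta$, the metric $4R^{-2}e^{\zeta+H_s}|dy|^2$ is the complete hyperbolic metric with cone angles $\pi(2-s_i)$ at $x_i$. Theorem 4 covers all limiting ratios $\Delta_i/c<1/24$ and all cross-ratios in $(0,1)$. It does not treat other exchanged representations.

### 1.4 Method

Lacoin, Rhodes and Vargas [LRV] control Liouville theory when the cosmological constant diverges as $\gamma^{-2}$. They use a Cameron–Martin shift to reduce the interaction to a remainder of the type $e^u-1-u$, control it with the Girsanov formula and the FKG inequality, and pass the BPZ equation to the limit weakly.

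Theorem 4 is a semiclassical limit like theirs. Our construction uses similar tools, with $\gamma$ fixed and the diverging constant $\mu e^{\gamma b}$. At finite $b$ the BPZ equation has an error term, equal to the response to a change of boundary data. The FKG inequality forces this response to vanish in the limit.

The step from the BPZ equation to a shift relation follows [Te, ZZ, KRV]. The Ward identity in Section 4 is modelled on loop equations for Coulomb gases [AHM]. Section 6 uses the multiple reflection method [GJ].

## 2. Two estimates

We use the following standard facts [RV, Be, Sh, DKRV].

**(a)** The measure $M$ is the local $L^1$ limit of its convolution regularizations, and it has no atoms. For $\alpha<Q$, the function $|y-x|^{-\gamma\alpha}$ is almost surely locally $M$-integrable.

**(b)** For a compactly supported signed measure $\nu$ with $G|\nu|$ bounded,
$$E_f\,e^{X(\nu)}=e^{\frac12\int G\nu\,d\nu}\,Z(f+G\nu)/Z(f).\tag{2.1}$$
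Similarly, $E_f[M(dy)]=R(y)^{\gamma^2/2}Z(f+\gamma G_y)Z(f)^{-1}dy$.

**(c)** The discrete Dirichlet free field and its Wick exponential converge jointly in law to $(X,\mathsf M)$.

**Lemma 5.** Let $\nu$ be a finite positive measure with compact support, and let $k\ge0$ be superharmonic. If $\int e^{\gamma(f+G\nu+k)}dM<\infty$ almost surely, then
$$e^{-\int k\,d\nu}\le\frac{Z(f+G\nu+k)\,Z(f)}{Z(f+G\nu)\,Z(f+k)}\le1 .$$

*Proof.* Mollifying $\nu$ approximates $G\nu$ from below and does not increase $\int k\,d\nu$. By balayage and mollification, $k$ is a pointwise limit of potentials $G\nu'\le k$ with $0\le\nu'\in C_c^\infty$. By dominated convergence we may therefore assume that $\nu$ is smooth and $k=G\nu'$. By truncation and $L^1$ approximation we may also assume that $e^{\gamma f}$ is continuous with compact support.

By (2.1), the two claims become
$$E_f\,e^{X(\nu)+X(\nu')}\ge E_f\,e^{X(\nu)}\,E_f\,e^{X(\nu')},\qquad E_{f+k}\,e^{X(\nu)}\le E_f\,e^{X(\nu)}.$$
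The lattice version of $P_f$ is a ferromagnetic Gaussian measure multiplied by single-site weights, so it satisfies the FKG inequality (see [GRS]). The density $dP_{f+k}/dP_f$ is decreasing in the field. Hence both inequalities hold on the lattice. They pass to the limit by (c) and Gaussian uniform integrability. ∎

For $f=h+G_A$, $\beta<Q$, and $z$ not a point of $A$, put
$$\lambda_f(\beta,z)=\log\frac{\langle V_\beta(z)A\rangle_h}{\langle A\rangle_h}=\frac{\beta^2}2\log R(z)+\beta f(z)+\log\frac{Z(f+\beta G_z)}{Z(f)}.$$
Let $\rho_f=e^{\lambda_f(\gamma,\cdot)}$. By (b), $E_f[e^{\gamma f}M(dy)]=\rho_f(y)\,dy$. Differentiating under the expectation gives
$$m_f(z):=\partial_\beta\lambda_f(0,z)=f(z)-\mu\gamma\int G_z\,\rho_f .$$

Apply Lemma 5 with $\nu=|\beta|\delta_z$, replacing $f$ by $f+\beta G_z$ when $\beta<0$. For $k\ge0$ superharmonic, with $f+k$ again of the above form, we obtain
$$\lambda_{f+k}(\beta,z)-\lambda_f(\beta,z)\ \text{ lies between $0$ and }\beta k(z),\qquad 0\le m_{f+k}-m_f\le k.\tag{2.2}$$
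If $A_{<i}$ denotes the first $i-1$ factors of $A$, then
$$\log\langle A\rangle_h=\sum_i\lambda^i(h),\qquad\lambda^i(h):=\lambda_{h+G_{A_{<i}}}(\alpha_i,x_i).\tag{2.3}$$
By (2.2), each $\lambda^i$ is monotone in $h$. Adding the charges of $B$ one at a time in (2.2) proves (1.3) for every $\langle\cdot\rangle_h$.

The upper bound in Lemma 5, with $k=G\nu$, also shows that
$$t\mapsto\log Z(f+tG\nu)\ \text{ is concave for }\nu\ge0.\tag{2.4}$$

**Lemma 6.** Put $\delta=\beta m_f(z)+\frac{\beta^2}2\log R(z)-\lambda_f(\beta,z)$. Then $\delta\ge0$ for all $\beta<Q$. Suppose that the closed disc of centre $z$ and radius $r$ lies in $\mathbb D$ and avoids $A$, and put $g(y)=\log_+(r/|y-z|)$. Then, for $\beta<2/\gamma$,
$$\delta\le\frac{\beta^2}2\log\frac{R(z)}r+\mu\int\big(e^{\gamma\beta g}-1-\gamma\beta g\big)\rho_f .$$

*Proof.* The first claim follows from (2.4). For the second, let $\omega$ be the uniform probability measure on the circle $|y-z|=r$. Then $G_z=g+G\omega$ and $\int G\omega\,d\omega=\log(R(z)/r)$. By (2.1),
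$$\frac{Z(f+\beta G_z)}{Z(f)}=\Big(\frac r{R(z)}\Big)^{\beta^2/2}E_f\exp\Big(\beta X(\omega)-\mu\int(e^{\gamma\beta g}-1)e^{\gamma f}dM\Big).$$
Differentiating (2.1) gives $E_fX(\omega)=-\mu\gamma\int(G_z-g)\rho_f$. Now apply Jensen's inequality. ∎

## 3. Proof of Theorem 1

Throughout this section $b\ge0$, and constants do not depend on $b$.

### 3.1 One-point functions

We first prove a quantum analogue of the Keller–Osserman bound. Apply (1.2) to an automorphism sending $z$ to $0$. It changes the boundary data by at most $C_z=Q\log\frac{1+|z|}{1-|z|}$. By monotonicity in $h$,
$$\begin{aligned}\lambda_b(\beta,z)+2\Delta_\beta\log R(z)&\ \text{ lies between the two numbers }\lambda_{b\pm C_z}(\beta,0),\\ m_b(z)+Q\log R(z)&\ \text{ lies between the two numbers }m_{b\pm C_z}(0).\end{aligned}\tag{3.1}$$
Together with (2.2), this gives $C^{-1}\le\rho_b(y)/\rho_b(0)\le C$ and $|m_b(y)-m_b(0)|\le C$ for $|y|\le\frac12$. On the other hand, rotation invariance gives
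$$m_b(\tfrac12)-m_b(0)=\mu\gamma\int\log_+\frac1{2|y|}\;\rho_b(y)\,dy.\tag{3.2}$$
Hence $\rho_b\le C$ on $\{|y|\le\frac12\}$.

The function $\Lambda_b(\beta)=\lambda_b(\beta,0)$ is concave by (2.4), and we have just shown that $\Lambda_b(\gamma)\le C$. For a fixed $\gamma'\in(\gamma,Q)$, monotonicity gives $\Lambda_b(\gamma')\ge\Lambda_0(\gamma')$. Concavity then yields $\Lambda_b(\gamma/2)\le C$.

Since $\gamma/2<2/\gamma$, Lemma 6 shows that the increasing function $b\mapsto m_b(0)$ is bounded. Lemma 6 now bounds $\Lambda_b(\beta)$ from above for $0<\beta<Q$, and from below for $\beta<0$. By monotonicity, $\Lambda_b(\beta)$ has a finite limit. We call this limit $\log U(\beta)$. It is concave, and $U(0)=1$.

By (3.1), locally uniformly,
$$\langle V_\beta(z)\rangle_b\to U(\beta)R(z)^{-2\Delta_\beta},\qquad m_b(z)\to\text{const}-Q\log R(z).$$
Since $\Delta_\gamma=1$ and $\int\log_+\frac1{2|y|}\,R^{-2}dy=\frac\pi2\log\frac43$, the limit of (3.2) gives
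$$U(\gamma)=\frac{2Q}{\pi\mu\gamma}.\tag{3.3}$$

### 3.2 Correlation functions and the measure

Each $\lambda^i(b)$ in (2.3) is monotone in $b$. By (2.2) it stays within $\sum_{j<i}|\alpha_i\alpha_j|G(x_i,x_j)$ of $\lambda_b(\alpha_i,x_i)$. So $\log\langle A\rangle_b$ converges, locally boundedly in the points, and (1.3) holds in the limit.

By monotonicity in $h$, the limit is unchanged if a fixed bounded harmonic function is added to $b$. Möbius covariance therefore follows from (1.2).

Let $\omega\ge0$ have compact support and bounded potential. Jensen's inequality, (2.1) and (2.4) give
$$0\le\log E_b\,e^{\pm\phi(\omega)}\mp\int m_b\,d\omega\le\tfrac12\int G\omega\,d\omega.\tag{3.4}$$
Hence $E_b\,\phi(\nu)^2\le C_K\|\nu\|_\infty^2$ for test functions supported in a compact set $K$. This bounds $\phi$ in $H^{-3/2}_{\rm loc}$ in mean square, which gives tightness in $H^{-2}_{\rm loc}$.

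Write a test function as $\nu=\nu_+-\nu_-$ with $0\le\nu_\pm\in C_c^\infty$. By (2.1), $\log E_h\,e^{\phi(\nu)}-\frac12\int G\nu\,d\nu$ equals
$$\Big[\int h\,d\nu_++\log\frac{Z(h+G\nu_+)}{Z(h)}\Big]-\Big[\int h\,d\nu_-+\log\frac{Z(h+G\nu_+)}{Z(h+G\nu)}\Big].$$
Both brackets increase with $h$, by Lemma 5. For $h=b$, the first bracket is bounded by (3.4). The difference is bounded by (3.4) and the Cauchy–Schwarz and Jensen inequalities.

So all Laplace transforms converge, and their limits are unchanged when a bounded harmonic function is added to $b$. This proves convergence to $P^{ZZ}$ and its invariance.

### 3.3 Removing the mollifier

Let $G_A^\varepsilon$ be the potential of the mollified charges of $A$.

**Lemma 7.** As $\varepsilon\to0$, $Z(b+G_A^\varepsilon)/Z(b+G_A)\to1$. The convergence is uniform in $b\ge0$, and uniform for $(x_i)$ in any compact subset of $\mathbb D^n$ on which the positive charges are distinct.

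*Proof.* Let $f,f'$ be the two functions $b+G_A^\varepsilon$ and $b+G_A$, in either order. They agree outside discs of radius $C\varepsilon$ around the points. With $\bar\alpha=\max_i\alpha_i^+<Q$, it follows that
$$\frac{Z(f')}{Z(f)}\ge E_f\exp\Big(-e^{\gamma b}\int w_\varepsilon\,dM\Big),\qquad w_\varepsilon(y)=C\sum_i|y-x_i|^{-\gamma\bar\alpha}\,1_{|y-x_i|\le C\varepsilon}.$$

Choose discs $D_1\Subset D_2\Subset D_3\Subset\mathbb D$ such that $D_1$ contains the support of $w_\varepsilon$. On $D_3$, the Markov property gives $X=X'+\mathfrak h$, where $X'$ is a free field on $D_3$ and $\mathfrak h$ is harmonic. There $M=e^{\gamma\mathfrak h}M'$, with $M'$ the chaos of $X'$.

Condition on the field outside $D_3$. Both the exponential above and the density of $P_f$ are decreasing in $X'$. The Gaussian FKG inequality [Pi] gives
$$\frac{Z(f')}{Z(f)}\ge E_f\Big[\Theta_\varepsilon\Big(\sup_{D_1}(\mathfrak h+b)\Big)\Big],\qquad\Theta_\varepsilon(t)=E\exp\Big(-e^{\gamma t}\int w_\varepsilon\,dM'\Big).$$
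By (a), $\Theta_\varepsilon(t)\to1$ for each $t$. This is uniform in the points, since an automorphism of $D_3$ moves any one of them to the centre.

It remains to show that the supremum is tight under $P_f$. We have $\mathfrak h(y)+b=(X+b)(\omega_y)$, where $\omega_y$ is harmonic measure on $\partial D_3$. By (2.1) and Lemma 5, $E_f\,e^{\pm(X+b)(\omega_y)}$ differs from $E_b\,e^{\pm\phi(\omega_y)}$ by a bounded factor. By (3.4) it is therefore bounded for $y\in D_2$. Tightness follows from $\sup_{D_1}|\mathfrak h+b|\le C\int_{D_2}|\mathfrak h+b|$.

Thus $\liminf Z(f')/Z(f)\ge1$ uniformly, for both orders of $f,f'$. ∎

Lemma 7 lets us exchange the limits in $b$ and $\varepsilon$, so $\langle A\rangle=\lim_\varepsilon E^{ZZ}A_\varepsilon$. For fixed $\varepsilon$, the function $E^{ZZ}A_\varepsilon$ is continuous in the points by (3.4). Hence $\lim_be^{b\sum\alpha_i}Z(b+G_A)/Z(b)$ is continuous wherever the positive charges are distinct. This completes the proof of Theorem 1. ∎

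The same continuity gives a fusion rule. For $\chi>0$ and $\alpha<Q$,
$$\lim_{z\to0}e^{\alpha\chi G(z,0)}\langle V_{-\chi}(z)V_\alpha(0)\rangle=U(\alpha-\chi).\tag{3.5}$$

## 4. The BPZ equation

From now on put
$$\chi=2/\gamma,\qquad a=\chi Q=1+\chi^2,\qquad\Delta_*=\Delta_{-\chi}=-\tfrac14(2+3\chi^2).$$
We work on $\mathbb H$, where the constant boundary value $b$ becomes $h_b(y)=b+Q\log(2/|y+i|^2)$. Define
$$\mathcal T=\sum_{i\ge1}\Big(\frac{\Delta_{\alpha_i}}{(z-x_i)^2}+\frac{\partial_{x_i}}{z-x_i}+\frac{\Delta_{\alpha_i}}{(z-\bar x_i)^2}+\frac{\partial_{\bar x_i}}{z-\bar x_i}\Big),\qquad\mathcal D=\frac{\partial_z^2}{\chi^2}+\frac{\Delta_*}{(z-\bar z)^2}+\frac{\partial_{\bar z}}{z-\bar z}+\mathcal T.$$

**Proposition 8.** $\mathcal D\langle V_{-\chi}(z)A\rangle=0$ in the sense of distributions on tuples of distinct points.

*Proof.* Write $A'=V_{-\chi}(z)A$, $(\alpha_0,x_0)=(-\chi,z)$, $h=h_b$ and $\mathcal N=\mathcal N_h(A')$. Put
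$$v(y)=\frac1{z-y},\quad v_0=v(\bar z),\quad j(y)=v(y)-v(\bar y),\quad\xi_y=v(y)\partial_y+v(\bar y)\partial_{\bar y},\quad p(y)=\partial_yh=-\frac Q{y+i}.$$

*Step 1: the free field.* From $\frac{v(x)-v(y)}{x-y}=v(x)v(y)$ we get
$$\begin{gathered}(\xi_x+\xi_y)G(x,y)=-\tfrac12j(x)j(y),\qquad\xi_x\log R(x)=v(x)v(\bar x),\qquad\partial_zG(z,x)=-\tfrac12j(x),\\(\xi_x+v_0\partial_{\bar z})G(z,x)=\tfrac12\big(v(x)^2-v(\bar x)^2+v_0j(x)\big).\end{gathered}\tag{4.1}$$
With sums over $i\ge1$, let $\Sigma=\sum\alpha_ij(x_i)$ and $\Sigma'=\sum\alpha_i(v(x_i)^2-v(\bar x_i)^2)$. Then
$$\frac{\partial_z^2\mathcal N}{\chi^2\mathcal N}=\Big(\frac\Sigma2+\frac{\chi v_0}2-p(z)\Big)^2-\frac{\Sigma'}{2\chi}-\frac{v_0^2}2-\frac{p'(z)}\chi,$$
and
$$\begin{aligned}\Big(v_0\partial_{\bar z}+\sum\xi_{x_i}\Big)\log\mathcal N={}&-\frac{\Sigma^2}4+\sum\frac{\alpha_i^2}4\big(v(x_i)^2+v(\bar x_i)^2\big)-\frac\chi2(\Sigma'+v_0\Sigma)\\&-\frac{\chi^2v_0^2}2+\sum\alpha_i(\xi h)(x_i)-\chi v_0\overline{p(z)}.\end{aligned}$$
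Add these and the zeroth-order terms of $\mathcal D$, using $\chi+\chi^{-1}=Q$ and $p^2=Qp'$. The result is
$$\mathcal D\mathcal N=\Big(\sum_{i\ge0}\alpha_ik(x_i)\Big)\mathcal N,\tag{4.2}$$
where
$$k(y)=Qv(\bar y)^2+v(y)\big(p(y)-p(z)\big)+v(\bar y)\big(\overline{p(y)}+p(z)\big).$$
The complex function $k$ is harmonic and bounded on $\mathbb H$, locally uniformly in $z$. Substitution shows that it vanishes at $y=i$.

*Step 2: a Ward identity.* Let $w\ge0$ be $C^1$ on $\mathbb H$, with $(1+|j|^2)w$ and $\operatorname{div}(w\xi)$ Lebesgue integrable. We claim that
$$E\Big[e^{-\int w\,d\mathsf M}\Big(\int\operatorname{div}(w\xi)\,d\mathsf M+\frac{\gamma^2}4\Big(\int jw\,d\mathsf M\Big)^2\Big)\Big]=0.\tag{4.3}$$

First suppose that $w$ has compact support in $\mathbb H\setminus\{z\}$. Let $X_\varepsilon$ be the mollified field, with covariance $G_\varepsilon$ and chaos $\mathsf M_\varepsilon$. The Cameron–Martin formula gives
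$$\xi_y\,E\big[{:}e^{\gamma X_\varepsilon(y)}{:}\,e^{-\int w\,d\mathsf M_\varepsilon}\big]=-\gamma^2E\Big[{:}e^{\gamma X_\varepsilon(y)}{:}\,e^{-\int w\,d\mathsf M_\varepsilon}\int\xi_yG_\varepsilon(y,y')\,w(y')\,\mathsf M_\varepsilon(dy')\Big].$$
Integrate against $w(y)\,dy$, integrate by parts on the left, and symmetrize on the right. The resulting kernel is $(\xi_y+\xi_{y'})G_\varepsilon$.

This kernel is uniformly bounded, because $\xi$ is Lipschitz on the support of $w$, and the singular part of $\nabla G_\varepsilon$ is odd in $y-y'$ and $O(|y-y'|^{-1})$. By (4.1) it equals $-\frac12j(y)j(y')$ when $|y-y'|>C\varepsilon$. Since $\mathsf M$ has no atoms and $t^2e^{-t}$ is bounded, letting $\varepsilon\to0$ gives (4.3).

In general, multiply $w$ by cutoffs $\eta_n$ vanishing near $\mathbb R$, $z$ and $\infty$. Since $\xi\operatorname{Im}y=v(y)v(\bar y)\operatorname{Im}y$, we can arrange $|\xi\eta_n|\le C(1+|j|^2)$. By Cauchy–Schwarz,
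$$e^{-\int w\,d\mathsf M}\Big|\int jw\,d\mathsf M\Big|^2\le\int|j|^2w\,d\mathsf M,\tag{4.4}$$
and the same holds for $\eta_nw$. Dominated convergence proves (4.3).

*Step 3: finite $b$.* Let $w=\mu R^{\gamma^2/2}e^{\gamma(h+G_{A'})}$ and
$$w_\delta=w\theta_\delta,\qquad\theta_\delta(y)=\prod_{i\ge1}\Big(\frac{|y-x_i|^2}{|y-x_i|^2+\delta^2}\Big)^{\gamma\alpha_i/2}.$$
The dependence on $z$ is through the factor $|y-z|^2/|y-\bar z|^2$. So $w_\delta$ is smooth in all variables, and $\partial_zw_\delta=jw_\delta$. Moreover $w_\delta$ and its derivatives in $(z,x)$ are $O((1+|y|)^{-4})$, and $w_\delta$ satisfies the hypotheses of Step 2.

Up to the constant $\mu$, the function $\mathcal Nw(y)$ is the free factor with an additional charge $\gamma$ at $y$. Since $\Delta_\gamma=1$, identity (4.2) for that configuration gives
$$\mathcal D(\mathcal Nw_\delta)+\mathcal N\operatorname{div}(w_\delta\xi)=\Big(\sum_{i\ge0}\alpha_ik(x_i)+\gamma k(y)+e_\delta(y)\Big)\mathcal Nw_\delta,$$
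where
$$e_\delta=\Big(\xi_y+\sum_{i\ge1}\xi_{x_i}\Big)\log\theta_\delta=\sum_{i\ge1}\frac{\gamma\alpha_i}2\frac{\delta^2}{|y-x_i|^2+\delta^2}\big(v(y)v(x_i)+v(\bar y)v(\bar x_i)\big).$$
With $F_\delta=e^{-\int w_\delta d\mathsf M}$, the chain rule now yields
$$\frac{\mathcal D(\mathcal NF_\delta)}{\mathcal NF_\delta}=\sum_{i\ge0}\alpha_ik(x_i)-\int(\gamma k+e_\delta)w_\delta\,d\mathsf M+\int\operatorname{div}(w_\delta\xi)\,d\mathsf M+\frac{\gamma^2}4\Big(\int jw_\delta\,d\mathsf M\Big)^2 .$$
Multiply by $\mathcal NF_\delta$ and take expectations. Differentiation under the expectation is justified by (4.4). The last two terms cancel by (4.3).

We have $|e_\delta|\le C(1+|j|)$ and $e_\delta\to0$ pointwise. By (a), $F_\delta\int e_\delta w_\delta\,d\mathsf M\to0$ almost surely. By (4.4) near $z$, and boundedness of $te^{-t}$ elsewhere, its expectation tends to zero locally boundedly in $(z,x)$. Letting $\delta\to0$, we obtain, in distributions,
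$$\mathcal D\langle A'\rangle_h=\langle A'\rangle_h\Big(\sum_{i\ge0}\alpha_ik(x_i)-\mu\gamma\int k\,\rho_{h+G_{A'}}\Big).$$

In the disc, $\rho_h\,dy$ is a finite rotation-invariant measure, and $k$ vanishes at the centre. So $\int k\rho_h=0$ by the mean value property. Therefore
$$\mathcal D\langle A'\rangle_{h_b}=\partial_t\langle A'\rangle_{h_b+tk}\big|_{t=0},\tag{4.5}$$
where the derivative is extended complex-linearly in $k$.

*Step 4: $b\to\infty$.* Each term $\lambda^i$ in (2.3) is monotone in $h$. Hence
$$\big|\partial_t\lambda^i(h_b+tk)|_{t=0}\big|\le2\|k\|_\infty\,|\partial_b\lambda^i(h_b)|.$$
Integrate (4.5) over $b\in[n,n+1]$. The right side is at most $C\sum_i|\lambda^i(h_{n+1})-\lambda^i(h_n)|$ in absolute value, which tends to zero locally boundedly. The left side tends to $\mathcal D\langle A'\rangle$ in distributions. ∎

Put $W(z)=V_{-\chi}(z)/\langle V_{-\chi}(z)\rangle$. Conjugating $\mathcal D$ by $R(z)^{-2\Delta_*}$ gives
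$$\Big[\partial_z^2+\frac{(2+3\chi^2)\partial_z+\chi^2\partial_{\bar z}}{z-\bar z}+\chi^2\mathcal T\Big]\langle W(z)A\rangle=0.\tag{4.6}$$

## 5. Proof of Theorem 2

By Möbius covariance, $\langle W(z)V_\alpha(x)\rangle=\langle V_\alpha(x)\rangle F(\tau)$, where $\tau=G(z,x)$ and $F$ is continuous. Insert this into (4.6), and use (4.1) together with $v(x)+v(\bar x)-2v_0=j(x)\coth\tau$. After dividing by $j(x)^2/4$ we get
$$F''+2a\coth\tau\,F'+4\chi^2\Delta_\alpha F=0 .$$
The exponents at $\tau=0$ are $0$ and $1-2a<0$. By (1.3), $F(0+)=1$. Hence
$$F(\tau)=e^{-\alpha\chi\tau}\,{}_2F_1(\alpha\chi,a;2a;1-e^{-2\tau}).$$
Let $\tau\to\infty$. Gauss's summation formula and (3.5) give
$$\frac{U(\alpha-\chi)}{U(\alpha)}=U(-\chi)\frac{\Gamma(2a)}{\Gamma(a)}\cdot\frac{\Gamma(\chi(Q-\alpha))}{\Gamma(\chi(Q-\alpha)+a)}\qquad(\alpha<Q).$$

Let $U_*$ be the right side of (1.4). It satisfies the same relation up to a factor independent of $\alpha$. So $\log(U/U_*)$ is the sum of a linear function and a continuous $\chi$-periodic function.

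We finish as in the Bohr–Mollerup theorem. The function $\log U$ is concave, and $(\log U_*)''\to0$ as $\alpha\to-\infty$. Translating by large multiples of $-\chi$ shows that the periodic part is concave, hence constant. Finally, $U(0)=U_*(0)=1$, and $U(\gamma)=U_*(\gamma)=2Q/(\pi\mu\gamma)$ by (3.3). Thus $U=U_*$. ∎

## 6. Proof of Theorem 3

### 6.1 The Hilbert space

In the disc, $\sigma$ is the reflection in a diameter. Under $P_b$, given the field on this diameter, the two halves are independent and are mirror images in law. Hence $E_b[F^\sigma F]\ge0$ when $F$ depends on one half. By Lemma 7 and the limit $b\to\infty$, we get $(A,A)\ge0$.

Let $\mathcal H$ be the resulting Hilbert space, and let $\Omega$ be the class of the empty product. Since correlation functions are continuous, we may also smear with compactly supported measures without changing $\mathcal H$.

Let $S_t$ be the dilation $V_\alpha(x)\mapsto e^{-2\Delta_\alpha t}V_\alpha(e^{-t}x)$. It is symmetric, and $L_nS_t=e^{-nt}S_tL_n$. By (1.3),
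$$(B,S_tA)=\langle B\rangle\langle A\rangle+O(e^{-t}).\tag{6.1}$$

If a symmetric map $T$ satisfies $(A,T^nA)\le C_AC_0^n$ for all $A$ and $n$, then $\|T\|\le C_0$, by iterating the Cauchy–Schwarz inequality. So $S_t=e^{-tL_0}$ is a self-adjoint contraction semigroup on $\mathcal H$.

For $|z|=1$, apply the same principle to the symmetric map $T_zA=S_1(W(z)S_1A)$. By (1.3) we can take $C_0=\exp(\chi^2\sum_{k\ge1}G(z,e^{2k}z))$, which is bounded uniformly in $z$.

Write $\Phi_{B,A}(z)=\langle B^\sigma W(z)A\rangle$. Then
$$|\Phi_{S_1B,S_1A}(e^{i\theta})|=|(B,T_{e^{i\theta}}A)|\le C\|B\|\|A\|,\qquad\lim_{\theta\to0}\Phi_{B,A}(e^{i\theta})=(B,A).\tag{6.2}$$
The limit again follows from (1.3).

### 6.2 An equation in the angle

Let $A,B\in\mathcal E$ and $z=e^{u+i\theta}$ with $u$ small. By dilation invariance, $\Phi_{B,A}$ is smooth in $u$, with $\partial_u\Phi_{B,A}=\Phi_{L_0B,A}-\Phi_{B,L_0A}$. Expanding $\mathcal T$ in geometric series gives
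$$z^2\mathcal T\Phi_{B,A}=\sum_{n\ge-1}z^{-n}\Phi_{B,L_nA}+\sum_{n\ge2}z^n\Phi_{L_nB,A}.$$
Translation invariance gives $\Phi_{B,L_{-1}A}=\Phi_{L_1B,A}-(\partial_z+\partial_{\bar z})\Phi_{B,A}$.

Multiply (4.6) by $-4z^2$ and use $z\partial_z=\frac12(\partial_u-i\partial_\theta)$. The real part at $u=0$ is
$$\big(\partial_\theta^2+2a\cot\theta\,\partial_\theta-\partial_u^2\big)\Phi_{B,A}=2\chi^2\big(\Phi_{L_0B,A}+\Phi_{B,L_0A}\big)+4\chi^2\sum_{n\ge1}\cos(n\theta)\big(\Phi_{L_nB,A}+\Phi_{B,L_nA}\big).\tag{6.3}$$

We will use an elementary fact. Suppose that $\Phi$ and $s$ are bounded and continuous on $(0,\pi)$, and that $\Phi''+2a\cot\theta\,\Phi'=s$. Since $\sin^{-2a}$ is not integrable at either end, $\sin^{2a}\theta\,\Phi'$ must vanish at both ends. Integrating the equation gives
$$|\Phi'|\le C\|s\|_\infty\sin\theta,\qquad\Phi'(\theta)=\frac{s(0+)}{1+2a}\,\theta+o(\theta)\ \text{ if $s(0+)$ exists}.\tag{6.4}$$

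### 6.3 The vacuum is the only primary state

Let $\mathfrak e(A)$ be the bottom of the support of the $L_0$-spectral measure of $A$, with $\mathfrak e(A)=\infty$ if $\|A\|=0$.

**Lemma 9.** If $A\in\mathcal E$ and $\mathfrak e(A)<\infty$, then $\ell_{\mathbf n}(A)\ne0$ for some word with $|\mathbf n|\le\mathfrak e(A)$.

*Proof.* If $\mathfrak e(A)=0$, then $\langle A\rangle\ne0$ by (6.1). By iteration it suffices to show the following: if $E:=\mathfrak e(A)\in(0,\infty)$, then $\mathfrak e(L_nA)\le E-n$ for some $n\ge1$.

Suppose not. Put $A_t=S_tA/\|S_tA\|$ and $\tilde A_t=S_{t-1}A/\|S_tA\|$, so that $A_t=S_1\tilde A_t$. By the spectral theorem, as $t\to\infty$,
$$\|S_tA\|=e^{-Et+o(t)},\qquad\|\tilde A_t\|=O(1),\qquad\|(L_0-E)^k\tilde A_t\|\to0\quad(k\ge1).$$
The norms $\|L_nA\|$ decay geometrically, because $A$ is supported in $\{|x|\le r\}$ for some $r<1$. Also $\inf_n(n+\mathfrak e(L_nA))>E$ by assumption. Therefore
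$$\sum_{n\ge1}\|L_n\tilde A_t\|\le\|S_tA\|^{-1}\sum_{n\ge1}e^{-(n+\mathfrak e(L_nA))(t-1)}\|L_nA\|\to0 .$$

Let $\Phi_t(\theta)=\Phi_{A_t,A_t}(e^{i\theta})$. By (6.2) and (6.3), these functions are uniformly bounded, satisfy $\Phi_t(0+)=1$, and solve
$$\Phi_t''+2a\cot\theta\,\Phi_t'=4\chi^2E\,\Phi_t+o(1)$$
uniformly in $\theta$. By (6.4) they are uniformly Lipschitz, so $\int_0^\pi\Phi_t^2\sin^{2a}\theta\,d\theta$ stays away from zero.

Multiplying the equation by $\Phi_t\sin^{2a}\theta$ and integrating gives
$$-\int_0^\pi(\Phi_t')^2\sin^{2a}\theta\,d\theta=4\chi^2E\int_0^\pi\Phi_t^2\sin^{2a}\theta\,d\theta+o(1).$$
The left side is nonpositive and the right side is eventually positive, a contradiction. ∎

We have $\ell_{\mathbf n}(L_0A)=|\mathbf n|\,\ell_{\mathbf n}(A)$. Let
$$\mathcal E_N=\{A\in\mathcal E:\ell_{\mathbf n}(A)=0\text{ for all }|\mathbf n|<N\}.$$
Then $L_n\mathcal E_N\subset\mathcal E_{N-n}$, and $\mathfrak e\ge N$ on $\mathcal E_N$ by Lemma 9.

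For any $A\in\mathcal E$, the element
$$A^{(N)}=\frac1{N!}\prod_{j=0}^{N-1}(L_0-j)\,A$$
lies in $\mathcal E_N$. It has the same values $\ell_{\mathbf n}$ as $A$ for $|\mathbf n|=N$. It follows that the spectrum of $L_0$ is contained in $\{0,1,2,\dots\}$.

Let $\Pi_N$ be the projection onto the eigenspace $\mathcal H_N$. Then $\Pi_NA=\Pi_NA^{(N)}$, and hence
$$\ell_{\mathbf n}(A)=0\ \text{ for all }|\mathbf n|=N\quad\Longrightarrow\quad\Pi_NA=0.\tag{6.5}$$
In particular, $\mathcal H_N=\Pi_N\mathcal E_N$ is finite-dimensional.

### 6.4 The Virasoro algebra

Define $W_{NN'}(\theta)=e^{N+N'}\Pi_NT_{e^{i\theta}}\Pi_{N'}$. For $B\in\mathcal E_N$ and $A\in\mathcal E_{N'}$, now put $B_t=e^{Nt}S_tB$ and $A_t=e^{N't}S_tA$. By (6.2), as $t\to\infty$,
$$\Phi_{B_t,A_t}(e^{i\theta})\to(\Pi_NB,W_{NN'}(\theta)\Pi_{N'}A)$$
uniformly in $\theta$. Consequently $W_{NN'}(0+)=\delta_{NN'}\mathrm{Id}$.

Every term of (6.3) converges in the same way. Indeed, $L_nA_t=e^{(N'-n)t}S_tL_nA$ tends to $\Pi_{N'-n}L_nA$ for $n\le N'$, and the terms with $n>N'$ have vanishing sum. The same holds for $B_t$.

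For $N\le N'$, the limiting equation therefore has a source with
$$s(0+)=4\chi^2(\Pi_NB,\Pi_NL_{N'-N}A).$$
By (6.4) and the symmetry of $T_z$,
$$W_{NN'}(\theta)=\delta_{NN'}+\kappa\theta^2\,\mathbf L_{N'-N}+o(\theta^2),\qquad\kappa=\frac{2\chi^2}{3+2\chi^2},\tag{6.6}$$
and this expansion may be differentiated once.

Equation (6.6) defines operators $\mathbf L_n:\mathcal H_N\to\mathcal H_{N-n}$ for $n\in\mathbb Z$, with $\mathcal H_N=0$ for $N<0$. They satisfy
$$\mathbf L_n^*=\mathbf L_{-n},\qquad\mathbf L_n\Pi_NA=\Pi_{N-n}L_nA\quad(n\ge0).\tag{6.7}$$
The second identity has been proved for $A\in\mathcal E_N$. It extends to all $A\in\mathcal E$ by applying (6.5) to $L_n(A-A^{(N)})$.

For $m\ge1$, the Leibniz rule gives, after smearing in $z=e^{u+i\theta}$ with $u<-1$,
$$L_m(W(z)A_t)-W(z)L_mA_t=e^{mu}\big(\cos m\theta\,\partial_u+\sin m\theta\,\partial_\theta+2\Delta_*d_m(\theta)\big)W(z)A_t,$$
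where
$$d_m(\theta)=(m+1)\cos m\theta-\frac{\sin(m+1)\theta}{\sin\theta}=-\frac{m^3-m}3\theta^2+O(\theta^4).$$
Apply $\Pi_N$ and let $t\to\infty$. Since $W(z)A_t=S_{-u-1}T_{e^{i\theta}}S_{u-1}A_t$, we have
$$\Pi_N(W(z)A_t)\to e^{(N-N')u}W_{NN'}(\theta)\Pi_{N'}A.$$
Using (6.7), we obtain
$$\mathbf L_mW_{N+m,N'}-W_{N,N'-m}\mathbf L_m=\big((N-N')\cos m\theta+\sin m\theta\,\partial_\theta+2\Delta_*d_m\big)W_{NN'}.$$
Compare the coefficients of $\theta^2$ using (6.6), with $n=N'-N-m$:
$$[\mathbf L_m,\mathbf L_n]=(m-n)\mathbf L_{m+n}-\frac{2\Delta_*}{3\kappa}(m^3-m)\delta_{m+n,0}.$$
The cases $m\le0$ follow from adjoints and the grading. These are the Virasoro relations, with central charge
$$-\frac{8\Delta_*}\kappa=\frac{(2+3\chi^2)(3+2\chi^2)}{\chi^2}=1+6Q^2=c.$$

By (6.7), $\ell_{\mathbf n}(A)=(\mathbf L_{-n_k}\cdots\mathbf L_{-n_1}\Omega,A)$. By (6.5), these vectors with $|\mathbf n|=N$ span $\mathcal H_N$. So $\bigoplus_N\mathcal H_N$ is a unitary highest weight module of weight $0$, and is therefore the irreducible vacuum module. Formula (1.5) is Parseval's identity in the basis indexed by the sets $\mathcal P_N$.

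Finally, let the test functions approach point masses, with $A=V_{\alpha_1}(i\sqrt q)$ and $B=V_{\alpha_2}(i\sqrt q)$. The vectors converge in $\mathcal H$, and $\ell_{\mathbf n}(A)=q^{|\mathbf n|/2}p_{\mathbf n}(\Delta_{\alpha_1})\langle A\rangle$, with the same formula for $B$. This gives (1.6), including convergence of the series. ∎

## 7. Proof of Theorem 4

Work in $\mathbb D$ with $A=V_{s_1/\gamma}(x_1)V_{s_2/\gamma}(x_2)$, so that $\gamma G_A=H_s$. Put $H^\pm=\sum_is_i^\pm G_{x_i}$.

By (2.2) and (3.3), as $b\to\infty$,
$$\mu\gamma^2\rho_b\uparrow\beta_\gamma R^{-2},\qquad\beta_\gamma=\frac{2Q\gamma}\pi,$$
and $\beta_\gamma\to4/\pi$ as $\gamma\to0$. By (2.2), both $\log(\rho_{b+G_A}/\rho_b)$ and $\gamma(m_{b+G_A}-m_b)$ lie in $[-H^-,H^+]$. Hence, uniformly in $b$ and $\gamma$,
$$\mu\gamma^2|\rho_{b+G_A}-\rho_b|\le Y:=C(e^{H^+}-e^{-H^-})R^{-2}.\tag{7.1}$$
Since $s_i<2$, we have $Y\in L^p_{\rm loc}$ for some $p>1$. Near the boundary $Y=O(1/R)$. So $G_zY$ is integrable, and $Y\in H^{-1}(\mathbb D)$ by Hardy's inequality.

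Let $r_s=\lim_b\rho_{b+G_A}/\rho_b$. By dominated convergence,
$$u_s^\gamma(z):=\lim_{b\to\infty}\gamma\big(m_{b+G_A}(z)-m_b(z)\big)=H_s(z)-\beta_\gamma\int G_z\,(r_s-1)R^{-2}.\tag{7.2}$$

Apply Lemma 6 with $\beta=\gamma$ to $f=b$ and to $f=b+G_A$, at a point $z\ne x_1,x_2$. Near $z$ we have $\mu\rho_f=O(\gamma^{-2})$, while $\int(e^{\gamma^2g}-1-\gamma^2g)=O(\gamma^4)$. Therefore
$$\log r_s(z)=u_s^\gamma(z)+O(\gamma^2).\tag{7.3}$$

By (7.1) and (7.2), the functions $u_s^\gamma-H_s$ are locally bounded and equicontinuous. Let $\zeta$ be a subsequential limit as $\gamma\to0$, and put $u_s=H_s+\zeta$. By (7.2) and (7.3),
$$\zeta(z)=-\frac4\pi\int G_z\,(e^{u_s}-1)R^{-2}.$$
Thus $\zeta\in H_0^1$ solves the Euler–Lagrange equation of $J(\cdot,s)$. Also $J(\zeta,s)<\infty$, since $u_s=O(R)$ near the boundary.

Convexity of $e^u-1-u$ now gives, for all $\zeta'$ and $s'$,
$$J(\zeta',s')\ge J(\zeta,s)+\frac1{4\pi}\int|\nabla(\zeta'-\zeta)|^2+\frac4\pi\int(H_{s'}-H_s)(e^{u_s}-1)R^{-2}.$$
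So $\zeta$ is the unique minimizer, and $r_s\to e^{u_s}$ without passing to a subsequence. The same inequality shows that $I$ is convex, with a subgradient whose $i$-th component is $\frac4\pi\int G_{x_i}(e^{u_s}-1)R^{-2}$.

Finally,
$$\gamma^2\partial_{s_1}\log Z(b+G_A)=-\mu\gamma^2\int G_{x_1}\rho_{b+G_A}.$$
Integrate this in $s_1$, subtract the same identity with $s_2=0$, and let $b\to\infty$ using (7.1). By (1.1) and (1.6),
$$\gamma^2\log\mathcal F_c=s_1s_2G(x_1,x_2)-\beta_\gamma\int_0^{s_1}dt\int G_{x_1}\big(r_{(t,s_2)}-r_{(t,0)}\big)R^{-2}.$$
Let $\gamma\to0$ by dominated convergence and integrate the subgradient. Since $I(0,0)=0$, the limit is
$$s_1s_2G(x_1,x_2)-I(s_1,s_2)+I(0,s_2)+I(s_1,0).\qquad∎$$
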